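\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\newcommand{\Ot}{\tilde O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tot}{\mathsf{tot}}
\newcommand{\inn}{\mathsf{in}}
\newcommand{\err}{\mathsf{err}}
\newcommand{\out}{\mathsf{out}}
\DeclareMathOperator{\last}{last}

\title{The Pass Complexity of Linear Programming}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how many passes over the constraints are needed to solve a linear program in small memory. For $n$ normalized inequalities in $d$ variables, tolerance $\gamma$, and $\poly(d)$ memory, we show that the answer is $\min\{\gamma^{-2/3},\sqrt d\}$, up to polylogarithmic factors and an arbitrarily small loss in the exponent of $d$. Building on the reusable sketched preconditioner of Karmarkar, O'Carroll, and Sidford, we give an algorithm with $\Ot(\gamma^{-2/3})$ passes and $\Ot(d+\gamma^{-4/3})$ memory. Its memory is nearly linear in $d$ whenever $\gamma^{-2/3}\le\sqrt d$. We then use nested sketches to compress hard instances, and prove that every randomized algorithm with polynomial memory needs $\tilde\Omega(\min\{\gamma^{-2/3},d^{1/2-\eta}\})$ passes for each fixed $\eta>0$. Thus the known $\Ot(\sqrt d)$-pass interior point method has the optimal exponent. We also show that approximating a minimum enclosing ball in high dimension takes $\tilde\Theta(\epsilon^{-1/3})$ passes.
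\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

We consider linear programs (LPs) with too many constraints to store. The constraints arrive in a stream, which may be read several times, and the goal is to use few passes and little memory. We work with the following feasibility problem. A linear objective can be added as one more constraint and optimized by binary search.

\begin{definition}[Streaming LP]\label{def:lp}
In the \emph{$\gamma$-LP problem}, for $\gamma\in(0,1)$, the input is a stream of $n$ pairs $(a_i,b_i)\in\B^d\times[-1,1]$, where $\B^d$ is the Euclidean unit ball. It is promised that some $x^\star\in\B^d$ satisfies $\ip{a_i}{x^\star}\le b_i$ for all $i$. The output is a point $\hat x\in\R^d$ with $\ip{a_i}{\hat x}\le b_i+\gamma$ for all $i$.
\end{definition}

Multi-pass linear programming goes back to Chan and Chen \cite{CC07}. With memory polynomial in $d$ and $\log n$, the best known dependence of the number of passes on the dimension is $\sqrt d$ \cite{LSZ23}. To our knowledge, it was open whether polylogarithmically many passes suffice.

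\paragraph{Our results.} We measure two resources.
\begin{itemize}
\item \emph{Passes}: the number of times the stream is read. This is at least one, and the order is the same each time.
\item \emph{Memory}: the number of bits kept between two consecutive items. Our lower bounds allow unlimited computation and randomness. Our algorithms run in polynomial time.
\end{itemize}
The notation $\Ot$ hides factors polylogarithmic in $n$, $d$, and the inverse accuracy.

\begin{theorem}[Few passes in small memory]\label{thm:upper}
The $\gamma$-LP problem can be solved with probability at least $2/3$ using $\Ot(\gamma^{-2/3})$ passes and $\Ot(d+\gamma^{-4/3})$ memory.
\end{theorem}

Our second result shows that no polynomial amount of memory substantially improves on the better of Theorem~\ref{thm:upper} and \cite{LSZ23}.

\begin{theorem}[Pass lower bound]\label{thm:lower}
For every $\eta\in(0,1/2)$ there is a constant $C$ such that the following holds for all integers $S\ge d\ge2$ and all $\gamma\in(0,1)$. Suppose an algorithm with memory $S$ solves, with probability at least $2/3$, every $\gamma$-LP instance with $d$ variables and at most $S^C$ constraints. Then it makes at least
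\[
\frac{\min\{\gamma^{-2/3},\,d^{1/2-\eta}\}}{(C\log_2S)^C}
\]
passes. This holds even if all coefficients have at most $C\log_2S$ bits.
\end{theorem}

The two regimes meet at $\gamma=d^{-3/4}$. For every larger $\gamma$, Theorem~\ref{thm:upper} attains the optimal exponent with only $\Ot(d)$ memory.

Both theorems extend to the \emph{$\epsilon$-minimum enclosing ball (MEB) problem}. There the input is a stream of points in $\R^d$, and the output is the center of an enclosing ball of radius at most $1+\epsilon$ times the optimum.

\begin{corollary}[Minimum enclosing ball]\label{cor:meb}
For $\epsilon\in(0,1)$, the $\epsilon$-MEB problem can be solved with probability at least $2/3$ using $\Ot(\epsilon^{-1/3})$ passes and $\Ot(d+\epsilon^{-2/3})$ memory. The pass lower bound of Theorem~\ref{thm:lower} holds for this problem with $\epsilon^{-1/3}$ in place of $\gamma^{-2/3}$.
\end{corollary}

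We now compare these results with earlier work; see Table~\ref{tab}.

\begin{table}[h]
\centering
\begin{tabular}{lcc}
\toprule
Method & Passes & Memory\\
\midrule
Constraint sampling \cite{Cla95,CC07,AKZ19} & $d$ & $\poly(d)$\\
Interior point method \cite{LS14,LSZ23} & $\sqrt d$ & $d^2$\\
Smoothing and acceleration$^*$ \cite{Nes05} & $\gamma^{-1}$ & $d$\\
Ball acceleration$^*$ \cite{CJJ20} & $\gamma^{-2/3}$ & $d^2$\\
Ball acceleration with a reused sketch$^*$ \cite{KOS26} & $\gamma^{-2/3}$ & at least $n+d$\\
Theorem~\ref{thm:upper} & $\gamma^{-2/3}$ & $d+\gamma^{-4/3}$\\
\midrule
Theorem~\ref{thm:lower} (lower bound) & $\min\{\gamma^{-2/3},d^{1/2-\eta}\}$ & any $\poly(d)$\\
\bottomrule
\end{tabular}
\caption{Bounds for the $\gamma$-LP problem, without polylogarithmic factors. Starred methods were not stated for streams; we list the cost of their direct adaptations.}\label{tab}
\end{table}

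\paragraph{Upper bounds.} The exponent $2/3$ is due to ball acceleration \cite{CJJ20}. What Theorem~\ref{thm:upper} adds is that this exponent is attainable in nearly the memory of gradient descent. For MEB, coreset methods take $O(\epsilon^{-1})$ passes \cite{BC03} and accelerated gradient methods take $\Ot(\epsilon^{-1/2})$ iterations \cite{SVZ11}. The method of \cite{CJJS24} has $\Ot(\epsilon^{-1/3})$ outer iterations and keeps a data structure over all the points.

\paragraph{Streaming lower bounds.} The bounds of \cite{CC07,GM08,AKZ19} concern exact LPs in constant dimension, where logarithmically many passes suffice. Assadi, Chen, and Khanna \cite{ACK19} prove polynomial pass lower bounds for weighted minimum $s$-$t$ cut, which is an LP. Their bounds use exponentially large weights and require memory subquadratic in the number of vertices. Theorem~\ref{thm:lower} allows any polynomial memory and needs only logarithmic precision.

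\paragraph{Additional related work.} The matrix-vector query complexity of finding a separating hyperplane at margin $\gamma$ is $\tilde\Theta(\gamma^{-2/3})$ \cite{KS25,KOS26b,WF26}. These lower bounds do not apply to passes, since one pass with $\poly(d)$ memory can compute an entire weighted Gram matrix, or a moment tensor of any fixed order. Our hard instance has a chain structure like that of Nemirovski's lower bound for parallel convex optimization \cite{Nem94}. The way it controls stray mass was suggested by the wall function of \cite{BJL19}. Those two results concern local oracles rather than explicit constraints.

\paragraph{Paper organization.} Section~\ref{sec:prelim} fixes notation and states the two outside results we use. Section~\ref{sec:overview} outlines the proofs. Sections~\ref{sec:reduce} and~\ref{sec:solve} give the algorithm, and Section~\ref{sec:hard} builds the hard instances. We prove the main results in Section~\ref{sec:main} and list remaining questions in Section~\ref{sec:conclusion}.

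\section{Preliminaries}\label{sec:prelim}

\paragraph{General notation.} We write $[n]=\{1,\dots,n\}$ and $\|\cdot\|$ for the Euclidean or operator norm. The norm of a linear functional is the Euclidean norm of its coefficients. In our algorithms, input numbers have $\Ot(1)$ bits. By repeating an item we may assume that $L:=\ln n\ge3$.

\paragraph{Matrix notation.} For positive definite $H$, let $\|v\|_H=(v^\top Hv)^{1/2}$. The symbol $\preceq$ denotes the Loewner order.

\begin{fact}[Matrix Chernoff bound \cite{Tro12}]\label{fact:chernoff}
Let $X_1,\dots,X_m$ be independent $d\times d$ matrices with $0\preceq X_t\preceq RI$ and $\E X_t=I$. Then $\|\frac1m\sum_tX_t-I\|\le\frac15$, except with probability at most $2d\exp(-m/(75R))$.
\end{fact}

\paragraph{Pointer chasing.} Let $N$ be even. Alice holds $f_A:[N]\to[N]$ and Bob holds $f_B:[N]\to[N]$. Put $f_i=f_A$ for odd $i$ and $f_i=f_B$ for even $i$. Let $z_0=1$ and $z_i=f_i(z_{i-1})$. We use a weak form of a theorem of Yehudayoff \cite{Yeh20}, which sharpens one of Nisan and Wigderson \cite{NW93}.

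\begin{fact}\label{fact:pc}
There is an absolute constant $c_0>0$ such that every public-coin protocol which has at most $k/2$ messages and outputs $z_k\bmod2$ with probability at least $2/3$ on every input communicates at least $c_0N/k-k\log_2N$ bits.
\end{fact}

\section{Technical overview}\label{sec:overview}

\subsection{Reduction to a regularized maximum}

Both of our algorithms minimize a function of the form
\begin{equation}\label{eq:G}
G(x)=\max_{i\in[n]}\{\ip{a_i}x+c_i\}+\tfrac12\|x\|^2,\qquad \|a_i\|\le1,\quad |c_i|\le1.
\end{equation}
The elementary reductions below are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:reductions}
The $\gamma$-LP problem reduces to minimizing \eqref{eq:G} to additive error $\gamma^2/2$. With one extra pass and $\Ot(d)$ extra memory, the $\epsilon$-MEB problem reduces to minimizing \eqref{eq:G} to additive error $\epsilon/4$. Finally, the $\gamma$-LP problem reduces, item by item, to the $(\gamma^2/24)$-MEB problem on $2n$ points in $\R^{d+1}$.
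\end{lemma}

\subsection{Motivation}

Our starting point is the classification algorithm of Karmarkar, O'Carroll, and Sidford \cite{KOS26}. The Hessian of a softmax has bounded trace, because the softmax weights have total mass one. Acceleration produces subproblems with substantial regularization, so only a few Hessian eigenvalues matter in each Newton system. Sketching the data on both sides therefore yields a small preconditioner. One right sketch serves all the adaptively chosen weights.

We use this idea directly in our algorithm. Our lower bound has a similar feature: an oblivious sketch whose size depends on mass, and hardly at all on dimension, can be reused along an adaptive sequence. The lower bound needs a different sketch and does not rely on the results of \cite{KOS26}.

\subsection{The algorithm}

For a temperature $\alpha\in(0,1]$, let
\[
\varphi_\alpha(x)=\ln\sum_{i\in[n]}\exp\big(\ip{a_i}x+c_i/\alpha\big).
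\]

\begin{definition}[Newton direction]
Let $H=\nabla^2\varphi_\alpha(x)+\mu I$. A vector $u$ is a \emph{Newton direction} for $(\alpha,x,\mu,g)$ if $\|u-H^{-1}g\|_H\le\frac12\|g\|_{H^{-1}}$.
\end{definition}

For $\epsilon\in(0,1)$, put $\lambda_\star=(\epsilon/(16L))^{1/3}$. Section~\ref{sec:reduce} proves the following.

\begin{proposition}\label{prop:outer}
There is a deterministic procedure that stores $O(1)$ vectors in $\R^d$ and returns $x$ with $G(x)\le\min G+\epsilon$. It accesses the input only through $\Ot(\epsilon^{-1/3})$ gradients of functions $\varphi_\alpha$ and Newton directions with $\mu\in[\lambda_\star,2]$.
\end{proposition}

This plays the role of the ball acceleration step in \cite{KOS26}. To keep track of memory, we give a direct proof. It combines the accelerated proximal point method \cite{Gul92,MS13} with Newton's method under decreasing regularization \cite{MBR19}.

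To compute a Newton direction, we sample $m=\Ot(1/\lambda_\star)$ pairs of constraints from the softmax distribution. Storing them would take $md$ numbers. We keep only their positions and their images under a fixed sketch of width $\Ot(m)$. This gives an $m\times m$ preconditioner, and further passes supply products with the sampled rows.

\subsection{Sketching a hard instance}

Pointer chasing is an LP with a variable $X_{i,z}$ for each step and pointer, and constraints $X_{i,f_i(z)}\ge X_{i-1,z}$. This LP has about $kN$ variables, so Fact~\ref{fact:pc} says nothing about algorithms that can store a solution.

However, the intended solution has mass one at each step. We therefore replace the $N$ variables of a step by a $q\times q$ table of counters, as in the count-min sketch \cite{CM05}. A pointer occupies one cell in each row. With a Reed--Solomon code choosing the cells, as in \cite{KS64}, two pointers share only an $\Ot(1/q)$ fraction of their cells. The constraints must tolerate these collisions, so each step multiplies the mass missing from the true pointer by $1+\Ot(1/q)$. This supports about $q$ steps in dimension $q^3$, which gives a bound of about $d^{1/3}$ passes.

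\subsection{Nesting the sketches}

To reach $\sqrt d$, we make a run of about $q$ steps behave like a single step. Each step of the run gets $q$ copies of its table, and the pointer at the start of the run selects one copy per step. We \emph{define} the mass of this pointer to be the average total mass in the selected copies. Then the stray mass in those copies is, on average, only what has been lost during the run itself. This gives a self-bounding inequality (Lemma~\ref{lem:sound}), under which the whole run loses about as much as one step.

The operation multiplies the number of steps by about $q$ and the dimension by about $q^2$. Applying it $h$ times gives about $q^h$ steps in dimension $q^{2h+2}$.

\section{Reducing the regularized maximum to linear systems}\label{sec:reduce}

In this section we prove Proposition~\ref{prop:outer}. Section~\ref{sec:newton} analyzes one Newton step, Section~\ref{sec:prox} uses such steps to compute proximal points, and Section~\ref{sec:accel} accelerates.

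\paragraph{Notation for Section~\ref{sec:reduce}.} Let $\lambda\le1$ be a power of two and $\alpha=\lambda^3$. Write $\varphi=\varphi_\alpha$ and
\[
F(x)=\varphi(x)+\tfrac\alpha2\|x\|^2,\qquad \Phi_\nu(x)=F(x)+\tfrac\nu2\|x-y\|^2,
\]
where $y\in\R^d$ is a given center and $\nu\in[\lambda,1]$. Let $p_x$ be the distribution on $[n]$ proportional to $\exp(\ip{a_i}x+c_i/\alpha)$. Then
\begin{equation}\label{eq:derivs}
\nabla\varphi(x)=\E_{i\sim p_x}a_i,\qquad \nabla^2\varphi(x)=\tfrac12\E_{i,j\sim p_x}(a_i-a_j)(a_i-a_j)^\top,
\end{equation}
with $i,j$ independent. The Hessian is a covariance matrix of trace at most one. Hence $\Phi_\nu$ is $3$-smooth and $\nu$-strongly convex.

We also have $v^\top\nabla^2\varphi(x)v=\min_t\E_{i\sim p_x}(\ip{a_i}v-t)^2$. Moving $x$ by $w$ changes each probability by a factor of at most $e^{2\|w\|}$. Therefore
\begin{equation}\label{eq:stable}
e^{-1}\nabla^2\Phi_\nu(x)\preceq\nabla^2\Phi_\nu(x+w)\preceq e\,\nabla^2\Phi_\nu(x)\qquad\text{if }\|w\|\le\tfrac12.
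\end{equation}

\subsection{Descent via Newton directions}\label{sec:newton}

\begin{lemma}\label{lem:descent}
Let $g=\nabla\Phi_\nu(x)\ne0$ and $\Delta=\Phi_\nu(x)-\min\Phi_\nu$. Let $u$ be a Newton direction for $(\alpha,x,\alpha+\nu,g)$, and let $\theta=\min\{\frac1{13},\frac1{2\|u\|}\}$. Then, for an absolute constant $c>0$,
\[
\Phi_\nu(x)-\Phi_\nu(x-\theta u)\ge c\min\{\Delta,\nu\}.
\]
\end{lemma}

\begin{proof}
Put $H=\nabla^2\Phi_\nu(x)$ and $\rho=\|g\|_{H^{-1}}$. The definition of a Newton direction gives $\ip gu\ge\rho^2/2$ and $\sqrt\nu\|u\|\le\|u\|_H\le3\rho/2$. By \eqref{eq:stable}, the decrease is at least
\[
\frac{\theta\rho^2}2-\frac{9e}8\theta^2\rho^2\ \ge\ \frac{\theta\rho^2}4\ \ge\ \min\Big\{\frac{\rho^2}{52},\frac{\sqrt\nu\rho}{12}\Big\}.
\]
It remains to show that $\frac e2\rho^2\ge\min\{\Delta,\nu/8\}$. For $\|w\|\le\frac12$, \eqref{eq:stable} gives
\[
\Phi_\nu(x)-\Phi_\nu(x+w)\le-\ip gw-\tfrac1{2e}\|w\|_H^2\le\tfrac e2\rho^2.
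\]
Let $x_\nu$ minimize $\Phi_\nu$, and let $D=\|x_\nu-x\|$. If $D\le\frac12$, take $w=x_\nu-x$, so the left side is $\Delta$. Otherwise take $w=(x_\nu-x)/(2D)$. By convexity the left side is at least $\Delta/(2D)$, and by strong convexity this is at least $\nu D/4\ge\nu/8$.
\end{proof}

Smoothness gives $\|g\|^2\le6\Delta$. So, from an initial gap $\Delta_0$, repeating this step reaches a point with $\|\nabla\Phi_\nu\|\le\nu$ in $O(\Delta_0/\nu+\log(2/\nu))$ steps.

\subsection{Proximal points via Newton steps}\label{sec:prox}

The routine $\textsc{Prox}(y)$ starts at $y$. For $\nu=1,\frac12,\frac14,\dots,\lambda$ in turn, it repeats the step of Lemma~\ref{lem:descent} until $\|\nabla\Phi_\nu\|\le\nu$. It returns the final point.

\begin{lemma}\label{lem:prox}
The point $x^+=\textsc{Prox}(y)$ satisfies $\|\nabla F(x^+)+\lambda(x^+-y)\|\le\lambda$. It is computed in $O\big((1+\|x^+-y\|^2)\log^2(2/\lambda)\big)$ steps.
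\end{lemma}

\begin{proof}
The first claim is the stopping rule. Let $x_\nu$ minimize $\Phi_\nu$ and let $D=\|x_\lambda-y\|$. Strong convexity gives $\|x^+-x_\lambda\|\le1$, so $D\le\|x^+-y\|+1$. Adding $\Phi_\nu(x_\nu)\le\Phi_\nu(x_\lambda)$ and $\Phi_\lambda(x_\lambda)\le\Phi_\lambda(x_\nu)$ shows that $\|x_\nu-y\|\le D$ for $\nu\ge\lambda$.

For $\nu=1$, the initial gap is at most $\frac32D^2$ by smoothness. For smaller $\nu$, the initial point $x$ has $\|\nabla\Phi_{2\nu}(x)\|\le2\nu$, so it minimizes $\Phi_{2\nu}$ to within $\nu$. Thus
\[
\Phi_\nu(x)\le\Phi_{2\nu}(x)\le\Phi_{2\nu}(x_\nu)+\nu\le\Phi_\nu(x_\nu)+\tfrac\nu2D^2+\nu.
\]
Each of the $O(\log(2/\lambda))$ values of $\nu$ therefore takes $O(D^2+\log(2/\lambda))$ steps.
\end{proof}

\subsection{Acceleration via proximal points}\label{sec:accel}

Given $x,v\in\R^d$, one outer iteration computes
\begin{equation}\label{eq:iter}
y=\frac{x+\lambda v}{1+\lambda},\qquad x^+=\textsc{Prox}(y),\qquad v^+=\frac{v+\lambda x^+-\lambda^{-2}\nabla F(x^+)}{1+\lambda}.
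\end{equation}
Let $x_F$ minimize $F$, and let $E(x,v)=F(x)-F(x_F)+\frac\alpha2\|v-x_F\|^2$. The next lemma bounds both the error and the distances that determine the cost of \textsc{Prox}.

\begin{lemma}\label{lem:potential}
$E(x^+,v^+)\le\frac1{1+\lambda}E(x,v)+\frac\lambda2\big(1-\|x^+-y\|^2\big)$.
\end{lemma}

\begin{proof}
Let $g=\nabla F(x^+)$. Since $F$ is $\alpha$-strongly convex,
\begin{align*}
F(x^+)-F(x)&\le\ip g{x^+-x},\\
\lambda\big(F(x^+)-F(x_F)\big)&\le\lambda\ip g{x^+-x_F}-\tfrac{\lambda\alpha}2\|x^+-x_F\|^2.
\end{align*}
The point $v^+$ minimizes $\psi(z)=\frac\alpha2\|z-v\|^2+\lambda\ip g{z-v}+\frac{\lambda\alpha}2\|z-x^+\|^2$. Moreover $\psi\ge-\frac{\lambda^2}{2\alpha}\|g\|^2=-\frac1{2\lambda}\|g\|^2$ everywhere. Hence
\[
\tfrac{(1+\lambda)\alpha}2\|v^+-x_F\|^2=\psi(x_F)-\psi(v^+)\le\psi(x_F)+\tfrac1{2\lambda}\|g\|^2.
\]
Adding the three inequalities gives
\begin{align*}
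(1+\lambda)E(x^+,v^+)-E(x,v)&\le(1+\lambda)\ip g{x^+-y}+\tfrac1{2\lambda}\|g\|^2\\
&\le\tfrac{1+\lambda}{2\lambda}\big(\|g+\lambda(x^+-y)\|^2-\lambda^2\|x^+-y\|^2\big).
\end{align*}
Now apply Lemma~\ref{lem:prox}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:outer}]
We run stages with $\alpha=1,\frac18,\frac1{64},\dots$. A stage turns a point $\bar x$ of $G$-error at most $16\alpha L$ into one of $G$-error at most $2\alpha L$. We start at $\bar x=0$, whose error is at most $\frac12$. We stop after the first stage with $2\alpha L\le\epsilon$, so $\lambda\ge\lambda_\star$ throughout.

A stage starts from $x=v=\bar x/\alpha$. For all $z$,
\begin{equation}\label{eq:sandwich}
G(\alpha z)\le\alpha F(z)\le G(\alpha z)+\alpha L.
\end{equation}
So the initial $F$-error is at most $17L$, and strong convexity gives $E\le34L$. Run \eqref{eq:iter} for $J=\lceil\lambda^{-1}\log_2(34L)\rceil$ iterations. By Lemma~\ref{lem:potential}, the final potential is at most
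\[
34L(1+\lambda)^{-J}+\tfrac{1+\lambda}2\le2<L.
\]
By \eqref{eq:sandwich}, the final point $\alpha x$ has $G$-error at most $2\alpha L$.

Summing Lemma~\ref{lem:potential} over the stage, and using $E\ge0$, gives $\sum\|x^+-y\|^2\le J+68L/\lambda$. By Lemma~\ref{lem:prox}, the stage takes $\Ot(1/\lambda)$ Newton steps. The total over all stages is $\Ot(1/\lambda_\star)$.
\end{proof}

\section{Linear system solving in a stream}\label{sec:solve}

Here we compute Newton directions in small memory. Fix $\delta\in(0,1)$ and let $m=\lceil300\lambda_\star^{-1}\ln(2d/\delta)\rceil$.

\subsection{One sketch for all iterations}

In \cite{KOS26}, the sketch can be reused because accurate solves hide its randomness. Our left sketch only selects rows, so a union bound suffices. We use limited independence, as in \cite{CW09}, to avoid storing the sketch.

\begin{lemma}\label{lem:sketch}
There is a random matrix $T\in\R^{d\times s}$ with $s=O(m\log n)$, described by $\Ot(m)$ bits, with the following property. With probability at least $0.9$, every vector $v$ in the span of any $2m$ of the $a_i$ satisfies
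\[
\tfrac12\|v\|^2\le\|T^\top v\|^2\le\tfrac32\|v\|^2.
\]
\end{lemma}

\begin{proof}
Let $t$ be even. Take the entries of $T$ to be $2t$-wise independent uniform signs, scaled by $s^{-1/2}$. A seed of $O(t\log(ds))$ bits suffices.

Fix a unit vector $v$ and let $Z=\|T^\top v\|^2-1$. The moment $\E Z^t$ is the same as under full independence. In that case $Z$ is an average of $s$ independent centered variables of bounded subexponential norm. Bernstein's inequality gives $(\E Z^t)^{1/t}=O(\sqrt{t/s}+t/s)$. This is at most $\frac18$ when $s$ is a large constant times $t$, and then $\Pr[|Z|>\frac14]\le2^{-t}$.

There are at most $n^{2m}$ spans. The unit sphere of each has a $\frac14$-net of size at most $9^{2m}$, and the norm of a quadratic form is at most twice its largest absolute value on such a net. A union bound with $t=O(m\log n)$ finishes the proof.
\end{proof}

\subsection{Solving the sketched systems}

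The two-level preconditioner below follows \cite{KOS26,DMY25}.

\begin{lemma}\label{lem:solve}
Suppose $T$ satisfies the conclusion of Lemma~\ref{lem:sketch}. Given $(\alpha,x,\mu,g)$ with $\mu\in[\lambda_\star,2]$, a Newton direction can be computed with probability at least $1-\delta$ in $O(\log(2/\lambda_\star))$ passes, storing $O(d+ms)$ numbers.
\end{lemma}

\begin{proof}
Let $H=\nabla^2\varphi_\alpha(x)+\mu I$. Use one pass to compute the normalizer of $p_x$, and another to draw independent indices $i_1,j_1,\dots,i_m,j_m$ from $p_x$. Let $B\in\R^{m\times d}$ have rows $(a_{i_t}-a_{j_t})^\top/\sqrt{2m}$. Given the indices, one pass computes $BT$, or the product of $B$ or $B^\top$ with a stored vector. We store $BT$ but not $B$.

Let $M=B^\top B+\mu I$. By \eqref{eq:derivs}, $H^{-1/2}MH^{-1/2}$ is an average of $m$ independent positive semidefinite matrices, each with mean $I$ and norm at most $4/\mu$. By Fact~\ref{fact:chernoff}, it is within $\frac15$ of $I$ with probability at least $1-\delta$. Its inverse is then within $\frac14$ of $I$, so
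\begin{equation}\label{eq:sample}
\|M^{-1}g-H^{-1}g\|_H\le\tfrac14\|g\|_{H^{-1}}.
\end{equation}

Put $K=BB^\top+\mu I$ and $\tilde K=(BT)(BT)^\top+\mu I$. Every vector $B^\top w$ lies in the span of $2m$ of the $a_i$. Hence $\frac12K\preceq\tilde K\preceq\frac32K$, however the indices depend on $T$. Starting from $w=0$, repeat
\[
w\gets w+\tfrac12\tilde K^{-1}(Bg-Kw).
\]
Each repetition takes two passes. The eigenvalues of $\frac12\tilde K^{-1}K$ lie in $[\frac13,1]$, so each repetition multiplies $\|w-K^{-1}Bg\|_K$ by at most $\frac23$. This error is initially at most $\|g\|$.

Return $u=(g-B^\top w)/\mu$. The Woodbury identity gives $M^{-1}g=(g-B^\top K^{-1}Bg)/\mu$, and $\|B^\top z\|\le\|z\|_K$ for all $z$. So after $O(\log(2/\lambda_\star))$ repetitions, $\|u-M^{-1}g\|\le\|g\|/12$. Since $H\preceq3I$, this implies $\|u-M^{-1}g\|_H\le\frac14\|g\|_{H^{-1}}$. Together with \eqref{eq:sample}, this shows that $u$ is a Newton direction.
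\end{proof}

\section{Reducing pointer chasing to linear programming}\label{sec:hard}

This section encodes pointer chasing in an LP of low dimension. We define the sketches and constraints in Section~\ref{sec:construct}, exhibit a solution in Section~\ref{sec:complete}, and show in Section~\ref{sec:sound} that approximate solutions follow the pointers. Section~\ref{sec:together} assembles the reduction.

\paragraph{Notation for Section~\ref{sec:hard}.} Fix $N$ and an integer $h\ge1$. Let $\kappa\ge(h+1)\log_2N$ be the smallest number for which $8\kappa$ is a power of four. Put $\Lambda=(8\kappa)^h$, and let $q\ge\Lambda^2$ be a power of four. Define
\[
r_\ell=\frac q{(8\kappa)^\ell}\quad(0\le\ell\le h),\qquad k=r_1r_2\cdots r_h.
\]
Then $r_\ell\ge\Lambda\ge2\kappa$ and $(q/\Lambda)^h\le k\le q^h$.

\subsection{Nested sketches and their constraints}\label{sec:construct}

\paragraph{Blocks.} The interval $[k]$ is the only block of level $h$. A block $I$ of level $\ell\ge1$ splits into consecutive intervals $I_1,\dots,I_{r_\ell}$ of equal length, which are blocks of level $\ell-1$. Blocks of level $0$ are single steps.

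\paragraph{Names.} A \emph{name} of level $\ell$ is a tuple $\sigma\in[N]^{h-\ell+1}$. It lists candidate pointers at the start of a block's ancestors and of the block itself. Its last entry is $\last\sigma$. Names of level $0$ are called \emph{full}. For a full name $e$, its prefix of level $\ell$ is $e|_\ell$.

Identify $[q]$ with the field $\mathbb F_q$. Since $q^\kappa\ge N^{h+1}$, we can assign to the names $\sigma$ of each level distinct polynomials $g_\sigma$ over $\mathbb F_q$ of degree less than $\kappa$. Any two of them agree at fewer than $\kappa$ points. This assignment does not depend on $f_A$ or $f_B$.

\paragraph{Variables.} Let $V_{-1}=\R$, and let $V_\ell$ be the space of $r_\ell\times q$ tables $x=(x_{c,j})$ with entries in $V_{\ell-1}$. For a name $\sigma$ of level $\ell$, write $x[\sigma,c]=x_{c,g_\sigma(c)}$ for the entry that $\sigma$ selects in row $c$.

Put $\tot(x)=x$ on $V_{-1}$. On $V_\ell$, define the linear functionals
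\[
\tot(x)=\frac1{r_\ell}\sum_{c,j}\tot(x_{c,j}),\qquad
\inn_\sigma(x)=\frac1{r_\ell}\sum_c\tot(x[\sigma,c]),\qquad
\err_\sigma=\frac{2\kappa}{r_\ell}(\tot-\inn_\sigma).
\]
For a full name $e$, define
\[
\out_e(x)=\begin{cases}\inn_e(x)-\err_e(x)&\text{on }V_0,\\ \out_e\big(x[e|_\ell,r_\ell]\big)&\text{on }V_\ell,\ \ell\ge1.\end{cases}
\]

\paragraph{Constraints.} For a block $I$ of level $\ell$, the system $\mathcal C(I)$ on $x\in V_\ell$ consists of the following homogeneous inequalities. If $\ell=0$, only (C1) is present.
\begin{enumerate}
\item[(C1)] For each name $\sigma$ of level $\ell$: $\ \err_\sigma(x)\ge0$.
\item[(C2)] For each $c\in[r_\ell]$ and $j\in[q]$: the system $\mathcal C(I_c)$ on the entry $x_{c,j}$.
\item[(C3)] For each name $\sigma$ of level $\ell$:
\[\inn_{(\sigma,\last\sigma)}(x[\sigma,1])\ge\inn_\sigma(x)-\err_\sigma(x).\]
\item[(C4)] For each $c<r_\ell$ and each full name $e$, with $\sigma=e|_\ell$ and $i=\max I_c$:
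\[\inn_{(\sigma,f_i(\last e))}(x[\sigma,c+1])\ge\out_e(x[\sigma,c]).\]
\end{enumerate}
Each inequality depends on at most one of $f_A$ and $f_B$.

\subsection{The intended solution}\label{sec:complete}

For a block $I$ and a name $\sigma$ of the same level $\ell$, we define an \emph{exit name} $e(I,\sigma)$ and a \emph{witness} $w(I,\sigma)\in V_\ell$. If $\ell=0$, the exit name is $\sigma$. The witness has $w[\sigma,c]=1$ for all $c$ and zeros elsewhere. If $\ell\ge1$, put
\begin{equation}\label{eq:children}
\sigma_1=(\sigma,\last\sigma),\qquad e_c=e(I_c,\sigma_c),\qquad \sigma_{c+1}=\big(\sigma,f_{\max I_c}(\last e_c)\big).
\end{equation}
The exit name is $e_{r_\ell}$. The witness has $w[\sigma,c]=w(I_c,\sigma_c)$ for all $c$ and zeros elsewhere.

By induction, $e(I,\sigma)$ has prefix $\sigma$, and
\begin{equation}\label{eq:follows}
\last\sigma=z_{\min I-1}\quad\Longrightarrow\quad\last e(I,\sigma)=z_{\max I-1}.
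\end{equation}

\begin{lemma}[Completeness]\label{lem:complete}
Let $w=w(I,\sigma)$. Then:
\begin{enumerate}
\item[(a)] $\tot(w)=\inn_\sigma(w)=1$ and $\err_\sigma(w)=0$.
\item[(b)] $0\le\inn_{\sigma'}(w)\le\err_{\sigma'}(w)$ for every other name $\sigma'$ of the same level.
\item[(c)] $\out_e(w)=1$ for $e=e(I,\sigma)$, and $\out_e(w)\le0$ for every other full name $e$.
\item[(d)] $w$ satisfies $\mathcal C(I)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on the level $\ell$. Each row of $w$ has one nonzero entry. That entry is selected by $\sigma$ and has $\tot=1$. This gives (a).

For $\sigma'\ne\sigma$, the value $\inn_{\sigma'}(w)$ is the fraction of rows in which $g_{\sigma'}$ and $g_\sigma$ agree. It is at most $\kappa/r_\ell\le\frac12$. Hence $\err_{\sigma'}(w)\ge\kappa/r_\ell$, which gives (b).

For $\ell=0$, (c) follows from (a) and (b). For $\ell\ge1$, the functional $\out_e$ reads an entry of the last row. This entry is $0$ or $w(I_{r_\ell},\sigma_{r_\ell})$, and it is the latter when $e=e(I,\sigma)$. So (c) follows by induction.

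For (d), constraint (C1) follows from (a) and (b). Constraint (C2) holds because every entry of row $c$ is zero or a witness for $I_c$. The left sides of (C3) and (C4) are nonnegative, so only inequalities with a positive right side need checking. In (C3), by (b), this happens only for the name $\sigma$, and then both sides are $1$. In (C4), by (c) at level $\ell-1$, it happens only for $e=e_c$. Then $e|_\ell=\sigma$, the name on the left is $\sigma_{c+1}$, and both sides are again $1$.
\end{proof}

\subsection{Approximate solutions follow the pointers}\label{sec:sound}

The point of the next lemma is that the coefficient of $\err_\sigma$ does not grow with the level.

\begin{lemma}[Soundness]\label{lem:sound}
Let $I$ be a block of level $\ell$. Suppose $x\in V_\ell$ violates each inequality of $\mathcal C(I)$ by at most $\xi\ge0$. Then every name $\sigma$ of level $\ell$ satisfies
\[
\out_{e(I,\sigma)}(x)\ge\inn_\sigma(x)-2\,\err_\sigma(x)-\zeta_\ell,\qquad\text{where }\zeta_\ell=8^\ell r_1\cdots r_\ell\,\xi.
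\]
\end{lemma}

\begin{proof}
For $\ell=0$ we have $\zeta_0=\xi$, and the claim is the inequality $\err_\sigma(x)\ge-\xi$ from (C1).

Let $\ell\ge1$ and $r=r_\ell$. With the notation \eqref{eq:children}, put
\[
M=\inn_\sigma(x),\quad u_c=\inn_{\sigma_c}(x[\sigma,c]),\quad o_c=\out_{e_c}(x[\sigma,c]),\quad \delta_c=\err_{\sigma_c}(x[\sigma,c]).
\]
Then $o_r=\out_{e(I,\sigma)}(x)$. By (C2) and (C1), $\delta_c+\xi\ge0$. Constraint (C3), the induction hypothesis, and constraint (C4) give, respectively,
\[
u_1\ge M-\err_\sigma(x)-\xi,\qquad o_c\ge u_c-2(\delta_c+\xi)-\zeta_{\ell-1},\qquad u_{c+1}\ge o_c-\xi.
\]
Every subtracted term other than $\err_\sigma(x)$ is nonnegative. Chaining the inequalities shows that $u_1,\dots,u_r$ and $o_r$ are all at least $M-\Delta$, where
\begin{equation}\label{eq:Delta}
\Delta=\err_\sigma(x)+2\sum_{c=1}^r\delta_c+r(3\xi+\zeta_{\ell-1}).
\end{equation}
By the definition of $\inn_\sigma$, we have $\sum_c\tot(x[\sigma,c])=rM$. Since $r_{\ell-1}=8\kappa r$,
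\[
\sum_c\delta_c=\frac{2\kappa}{r_{\ell-1}}\sum_c\big(\tot(x[\sigma,c])-u_c\big)=\frac1{4r}\sum_c(M-u_c)\le\frac\Delta4.
\]
Substitute this into \eqref{eq:Delta} and use $\xi\le\zeta_{\ell-1}$. We obtain $\Delta\le2\,\err_\sigma(x)+8r\zeta_{\ell-1}$, which proves the lemma.
\end{proof}

\subsection{Assembling the reduction}\label{sec:together}

\begin{proposition}\label{prop:hard}
Suppose that $d\ge q^{2h+2}$ and $\gamma k^{3/2}\le\Lambda^{-(h+3)}$. Without communicating, Alice and Bob can write lists of constraints, of lengths independent of their inputs, that together form a $\gamma$-LP instance in $d$ variables with at most $3d^2N^{h+1}$ constraints. One fixed coordinate of any solution determines $z_k\bmod2$.
\end{proposition}

\begin{proof}
The variables are $x\in V_h$ and $y\in\R$. Their number is $1+\prod_{\ell=0}^hqr_\ell\le q^{2h+2}$, and we pad with unused variables. Let $\sigma=(1)$, a name of level $h$. The constraints are $\mathcal C([k])$, the inequalities $\inn_\sigma(x)\ge1$ and $\err_\sigma(x)\le0$, and, for each full name $e$,
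\begin{equation}\label{eq:answer}
\out_e(x)\le\begin{cases}y/\sqrt q&\text{if }f_k(\last e)\text{ is odd},\\ 1-y/\sqrt q&\text{if }f_k(\last e)\text{ is even}.\end{cases}
\end{equation}
Bob writes the constraints that involve $f_B$, and Alice writes the rest. The vector $x$ contains at most $d$ tables over all levels. Each contributes at most $(q+1)N^{h+1}$ inequalities of types (C1), (C3), and (C4). This gives the stated count.

\emph{Feasibility.} Let $e^\star=e([k],\sigma)$. By \eqref{eq:follows}, $f_k(\last e^\star)=z_k$. By Lemma~\ref{lem:complete}, all constraints hold at $x=w([k],\sigma)$ and $y=\sqrt q\,(z_k\bmod2)$. The witness has $qk$ coordinates equal to one and the rest zero. So this solution has norm at most $R:=2\sqrt{qk}$.

\emph{Normalization.} On $V_\ell$, all coefficients of $\tot$ equal $1/(r_0\cdots r_\ell)$. Hence $\|\tot\|^2=\prod_{i=0}^\ell(q/r_i)\le\Lambda^h$. The functional $\inn_{\sigma'}$ keeps a $1/q$ fraction of these coefficients, and $\tot-\inn_{\sigma'}$ keeps the others. Since $r_\ell\ge q/\Lambda\ge\sqrt q$, every name $\sigma'$ satisfies
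\[
\|\inn_{\sigma'}\|\le\frac{\Lambda^{h/2}}{\sqrt q},\qquad \|\err_{\sigma'}\|\le\frac{2\kappa\Lambda^{h/2}}{\sqrt q}.
\]
Each constraint involves at most one functional $\err$ and at most two terms of the form $\inn$ or $y/\sqrt q$. So its linear part has norm at most $\beta:=\Lambda^{h+1}/\sqrt q$.

Substitute $(x,y)=R(x',y')$ and divide each constraint by $\beta R$. The result is an instance of Definition~\ref{def:lp}. A solution to it violates each original constraint by at most $\xi=\gamma\beta R=2\gamma\Lambda^{h+1}\sqrt k$.

\emph{Decoding.} By Lemma~\ref{lem:sound}, such a solution has $\out_{e^\star}(x)\ge1-3\xi-8^hk\xi$. The right side of \eqref{eq:answer} for $e^\star$ is therefore at least
\[
1-(8^hk+4)\xi\ \ge\ 1-\Lambda k\xi\ =\ 1-2\gamma\Lambda^{h+2}k^{3/2}\ \ge\ 1-\frac2\Lambda\ >\ \frac12.
\]
So $z_k$ is odd exactly when $y/\sqrt q>\frac12$.
\end{proof}

\section{Main results}\label{sec:main}

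We first combine Sections~\ref{sec:reduce} and~\ref{sec:solve}.

\begin{theorem}[Streaming minimization of a regularized maximum]\label{thm:G}
For $\epsilon\in(0,1)$, the function \eqref{eq:G} can be minimized to additive error $\epsilon$, with probability at least $2/3$, using $\Ot(\epsilon^{-1/3})$ passes and $\Ot(d+\epsilon^{-2/3})$ memory.
\end{theorem}

\begin{proof}
Let $Q=\Ot(\epsilon^{-1/3})$ bound the number of calls in Proposition~\ref{prop:outer}, and put $\delta=1/(10Q)$. Draw $T$ once. Compute each gradient in one pass using \eqref{eq:derivs}, and each Newton direction using Lemma~\ref{lem:solve} with fresh indices. Abort if more than $Q$ calls are made. With probability at least $0.8$, the sketch is good and all calls succeed. There are $\Ot(Q)$ passes, and $O(d+ms)=\Ot(d+\epsilon^{-2/3})$ numbers are stored.

It remains to bound the precision. Let $P=nd/\epsilon$. Exponentials are accumulated relative to the largest exponent seen so far, so each normalizer lies in $[1,n]$. All iterates have norm $P^{O(1)}$, because $\|x_F\|\le1/\alpha$, the potential $E$ is $O(L)$, and a Newton step has length at most $\frac12$.

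Round every stored number to a multiple of $P^{-C'}$. A pass is a sum of $n$ terms, the iteration in Lemma~\ref{lem:solve} is a contraction, and $\tilde K\succeq\lambda_\star I$. So each gradient, Newton direction, and update has error $P^{O(1)-C'}$. The law of the sampled indices changes by the same amount in total variation. On the other hand, the stopping tests have thresholds at least $\lambda_\star$, each Newton step taken gains $\Omega(\lambda_\star^2)$, and each stage ends with a margin of $L-2\ge1$ in its potential. Thus, for a large constant $C'$, rounding affects only the constants in the bounds above.
\end{proof}

Theorem~\ref{thm:upper} and the algorithm of Corollary~\ref{cor:meb} follow from Theorem~\ref{thm:G} and Lemma~\ref{lem:reductions}. We turn to the lower bound.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By enlarging $C$, we may assume that $S$ exceeds any given constant. Take $h=\lceil1/(2\eta)\rceil$, so that $h/(2h+2)\ge\frac12-\eta$. Let $N=2S^4$ and define $\kappa$ and $\Lambda$ as in Section~\ref{sec:hard}. Then $\Lambda=O(h\log S)^h$. Put
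\[
P=\min\{\gamma^{-2/3},\,d^{h/(2h+2)}\}.
\]
If $P<\Lambda^{3h+3}$, the claimed bound is at most one for large $C$. Otherwise, let $q$ be the largest power of four with $q^h\le P/\Lambda^{h+3}$. Then $q\ge\Lambda^2$ and
\[
\frac P{4^h\Lambda^{2h+3}}\le k\le\frac P{\Lambda^{h+3}}\le S.
\]
Also $q^{2h+2}\le d$ and $\gamma k^{3/2}\le\Lambda^{-(h+3)}$, so Proposition~\ref{prop:hard} applies. Its instance has $S^{O(h)}$ constraints. Each coefficient is a sum of $O(1)$ signed powers of two with exponents of size $O_h(\log S)$.

Suppose the algorithm makes $p\le k/4$ passes. Place Alice's constraints before Bob's. The players run the algorithm with public coins and exchange its memory whenever the stream changes hands. After $2p-1$ messages, Bob has the output and announces $z_k\bmod2$. This protocol is correct with probability at least $2/3$, has at most $k/2$ messages, and sends at most $kS\le S^2$ bits. Fact~\ref{fact:pc} requires at least $2c_0S^3-S\log_2(2S^4)$ bits, a contradiction for large $S$. Hence $p>k/4$, which is the claimed bound.
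\end{proof}

The lower bound of Corollary~\ref{cor:meb} follows from the last part of Lemma~\ref{lem:reductions}, with $\gamma=\sqrt{24\epsilon}$ and dimension $d-1$. It is trivial if $\epsilon\ge1/24$ or $d=2$.

\section{Conclusion}\label{sec:conclusion}

We determined the pass complexity of linear programming with polynomial memory, up to polylogarithmic factors and a factor $d^\eta$. The lower bound is proved for two-party protocols. It therefore also covers iterative methods that keep arbitrary state for each constraint, as long as each iteration couples the constraints only through $\poly(d)$ sums of $\poly(d)$ bits each.

Three questions remain. The first is whether the loss of $d^\eta$ can be made polylogarithmic. The second is whether $\Ot(\sqrt d)$ passes and $\Ot(d)$ memory can be achieved together for $\gamma\ll d^{-3/4}$. The third concerns LPs with few constraints: our hard instances have a large polynomial number of them, so they give no bound for graph problems such as bipartite matching.

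\appendix

\section{Reductions between the problems}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:reductions}]
\emph{From LP to \eqref{eq:G}.} Put $c_i=-\gamma b_i$. Then $G(\gamma x^\star)\le\gamma^2/2$. A point $x$ of error at most $\gamma^2/2$ has $G(x)\le\gamma^2$. So $\ip{a_i}{x/\gamma}\le b_i+\gamma$ for all $i$.

\emph{From MEB to \eqref{eq:G}.} Let the points be $v_1,\dots,v_n$, not all equal. Using one pass, translate and scale so that $v_1=0$ and $\max_i\|v_i\|=1$. The optimal radius $\rho$ is then at least $\frac12$. With $a_i=-v_i$ and $c_i=\frac12\|v_i\|^2$, we have $2G(x)=\max_i\|x-v_i\|^2$. A point of error at most $\epsilon/4$ gives squared radius at most $\rho^2+\epsilon/2\le(1+\epsilon)^2\rho^2$.

\emph{From LP to MEB.} Replace constraint $i$ by the two points $(-a_i,\pm t_i)$, where
\[
t_i=(3-\|a_i\|^2-2\gamma b_i)^{1/2}.
\]
The squared distance from a center $(x,y)$ to the farther of the two is
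\[
\|x+a_i\|^2+(|y|+t_i)^2\ \ge\ 3+\|x\|^2+2\big(\ip{a_i}x-\gamma b_i\big),
\]
with equality if $y=0$. So the center $(\gamma x^\star,0)$ gives radius at most $\rho_0=(3+\gamma^2)^{1/2}$.

Round the points so that each moves by at most $\gamma^2/72$. A $(1+\gamma^2/24)$-approximate center $(x,y)$ for the rounded points has radius at most $(1+\gamma^2/12)\rho_0$ on the exact ones. The square of this radius is at most $3+2\gamma^2$. Hence $\ip{a_i}x-\gamma b_i\le\gamma^2$ for all $i$, and $x/\gamma$ solves the $\gamma$-LP instance.
\end{proof}

\end{document}
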